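\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\def\cL{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\one{\mathbf{1}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\allowdisplaybreaks
\title{\Large\bf The scaling limit of the stochastic KPP front\\ in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the KPP equation with Wright--Fisher noise on $\R\times\Z^d$, $d\ge1$, as the population density $N$ tends to infinity. Ahead of the front the solution behaves like a supercritical super-Brownian motion, whose extremal clusters drive the front. We show that, on the time scale $\log^3N$ and the transverse length scale $\log^{3/2}N$, the exponential of the centered front position converges in law to the solution of the stochastic heat equation with multiplicative $1$-stable noise. This holds in every dimension. The centering velocity is explicit up to $o(\log^{-3}N)$, and the front looks locally like the critical traveling wave.
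\end{abstract}

\noindent{\bf Keywords and Phrases}: Stochastic KPP equation, super-Brownian motion, pulled front, Brunet--Derrida correction, stochastic heat equation, stable noise.

\section{Introduction}

\subsection{The stochastic KPP equation and super-Brownian motion}

Let $d\ge1$, let $\Delta$ be the nearest-neighbor Laplacian on $\Z^d$, and let $\dot{\mathcal W}_j$, $j\in\Z^d$, be independent space-time white noises on $[0,\infty)\times\R$. For $N>0$ consider the equation
\begin{equation}\label{model}
\partial_sU=\partial_x^2U+\Delta U+U(1-U)+\sqrt{\frac2N\,U(1-U)}\;\dot{\mathcal W}_j,
\qquad (s,x,j)\in(0,\infty)\times\R\times\Z^d .
\end{equation}
It describes the frequency of a favored type in a population of density $N$ living in $d+1$ dimensions. By a solution we mean an adapted field with values in $[0,1]$, continuous in $(s,x)$, that satisfies \eqref{model} in the mild sense. One is obtained in the usual way, by approximating the noise coefficient with Lipschitz functions \cite{Shiga}. Our results apply to any solution.

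Where $U$ is small, $NU$ evolves approximately as the density of a supercritical superprocess with branching mechanism $\psi(\lambda)=-\lambda+\lambda^2$, whose motion is Brownian in $x$ and a random walk in $j$. Some microscopic cutoff in the transverse directions is needed, because super-Brownian motion has no density in dimension two or more. The lattice provides it.

\subsection{Maximal position and front position}

Bramson \cite{Bramson} located the maximum of branching Brownian motion. A\"id\'ekon et al.\ \cite{ABBS} and Arguin et al.\ \cite{ABK} described the particles near it. Ren, Song and Zhang \cite{RSZ} obtained the corresponding results for super-Brownian motion: its extremes form clusters, placed according to a Poisson process with exponential intensity. In the normalization of \eqref{model} the intensity is proportional to $e^{-x}dx$. A cluster at $x$ contributes an amount proportional to $z=e^x$ to the later population, so these contributions have intensity $z^{-2}dz$.

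In \eqref{model} the growth is limited by competition, and the front is pulled by such clusters. In one dimension, Mueller and Sowers \cite{MS} constructed the random traveling wave. Brunet and Derrida \cite{BD} predicted that its speed is close to $2-\pi^2/\log^2N$, and Mueller, Mytnik and Quastel \cite{MMQ} proved this. Brunet et al.\ \cite{BDMM} argued that rare advanced clusters make the front jump on the time scale $\log^3N$, and that they replace $\log N$ by $\log N+3\log\log N$ in the speed. This picture was established for particle systems on the line by Berestycki, Berestycki and Schweinsberg \cite{BBS} and by Maillard \cite{Maillard}. For fully pushed fronts on the line, see Etheridge et al.\ \cite{EFHP}.

In dimension two and higher the front is a random interface, and one wants to know which equation governs it. The usual model of a growing interface is the KPZ equation, whose exponential solves the heat equation with multiplicative Gaussian noise \cite{BG}. Tripathy and van Saarloos \cite{TvS} argued that pulled fronts escape this description. Simulations with demographic noise \cite{Moro,NCM} nevertheless found KPZ exponents at large scales. We know of no earlier rigorous result on the fluctuations of this interface. We identify its scaling limit as $N\to\infty$.

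\subsection{The heat equation with stable noise}

Let $\Pi$ be a Poisson random measure on $(0,\infty)\times\R^d\times(0,\infty)$ with intensity $dt\,dy\,z^{-2}dz$, and let $\widetilde\Pi$ be its compensated version. Then
$$
\xi(dt,dy)=\int_{z\le1}z\,\widetilde\Pi(dt,dy,dz)+\int_{z>1}z\,\Pi(dt,dy,dz)
$$
is a totally skewed $1$-stable white noise. For bounded $\cZ_0\ge0$ consider
\begin{equation}\label{SHE}
\partial_t\cZ=\Delta\cZ+\cZ\,\dot\xi,\qquad \cZ(0,\cdot)=\cZ_0,
\end{equation}
where $\Delta$ is now the Laplacian on $\R^d$. Put $q=1+1/(4d)$. A solution of \eqref{SHE} is a nonnegative predictable field, for a filtration in which $\Pi$ is Poisson, with two properties. First, for every $T$ there is $R$ such that
\begin{equation}\label{class}
\int_0^T\!\!\int e^{-R|y|}\cZ(t,y)^q\,dy\,dt<\infty\quad\mbox{a.s.}
\end{equation}
Second, for every $f\in C_c^\infty(\R^d)$, almost surely, for almost every $t$,
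$$
\langle\cZ_t,f\rangle=\langle\cZ_0,f\rangle+\int_0^t\langle\cZ_s,\Delta f\rangle\,ds+\int_0^t\!\!\int f(y)\cZ(s,y)\,\xi(ds,dy).
$$
Equations of this type were studied by Chong \cite{Chong} and by Berger, Chong and Lacoin \cite{BCL}. They give the partition function of the continuum directed polymer in L\'evy noise of Berger and Lacoin \cite{BL}. We need uniqueness in the class \eqref{class}, and include a short proof.

\begin{proposition}\label{prop:unique}
Every solution of \eqref{SHE} agrees almost everywhere with the same measurable function of $\Pi$. In particular, its law on $L^1_{\rm loc}([0,\infty)\times\R^d)$ is determined by $\cZ_0$.
\end{proposition}

\subsection{Main results}

Let $w$ be the critical traveling wave, that is, the decreasing solution of
$$
w''+2w'+w-w^2=0,\qquad w(-\infty)=1,\quad w(\infty)=0 .
$$
We fix its translate, and define the constant $b$, by the classical asymptotics $e^xw(x)=x+b+o(1)$ as $x\to\infty$. Let $\gamma_E$ be Euler's constant, and put
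\begin{equation}\label{cN}
\eps_N^2=\frac{2\pi^2}{\log^3N},\qquad
c_N=2-\frac{\pi^2}{\log^2N}+\eps_N^2\Big[\frac{d+2}{2}\big(3\log\log N-\log(2\pi^2)\big)+2b+\gamma_E-1\Big].
\end{equation}
Fix a bounded continuous function $h_0$ on $\R^d$. We start \eqref{model} from the slowly varying front
$$
U(0,x,j)=w\big(x-h_0(\eps_Nj)\big).
$$
The front position is $m(s,j)=\sup\{x:U(s,x,j)\ge w(0)\}$, with $\sup\emptyset=-\infty$. Its centered and rescaled version is
$$
H_N(t,y)=m\big(t/\eps_N^2,\lfloor y/\eps_N\rfloor\big)-c_Nt/\eps_N^2,\qquad t\ge0,\ y\in\R^d .
$$

\begin{theorem}\label{thm:main}
For every $d\ge1$, as $N\to\infty$, the field $e^{H_N}$ converges in law in $L^1_{\rm loc}([0,\infty)\times\R^d)$ to the solution of \eqref{SHE} with $\cZ_0=2e^{h_0}$.
\end{theorem}

The height $H_N$ also determines the local profile of the solution. We use the convention $w(x+\infty)=0$.

\begin{theorem}\label{thm:profile}
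For every $X>0$,
$$
\sup_{|x|\le X}\Big|U\big(t/\eps_N^2,\;c_Nt/\eps_N^2+x,\;\lfloor y/\eps_N\rfloor\big)-w\big(x-H_N(t,y)\big)\Big|\longrightarrow0
$$
in $d\P\,dt\,dy$-measure on compact sets of $(t,y)$.
\end{theorem}

\begin{remark}\rm
The interface thus converges to $\log\cZ$, a version of the KPZ equation with stable noise in place of Gaussian noise. The limit is function-valued in every dimension, whereas the Gaussian heat equation has function-valued solutions only for $d=1$. The term $3\log\log N$ of \cite{BDMM} becomes $\frac32(d+2)\log\log N$, which is $\frac92\log\log N$ in the plane. The factor $2$ in $\cZ_0$ comes from an initial layer, during which the tail of $w$ relaxes to a sine profile.
\end{remark}

\begin{remark}\rm
The theorems concern times of order $\log^3N$, and convergence as functions of $(t,y)$. We do not prove convergence at a fixed time. We also make no claim about the speed or the roughness exponents as $s\to\infty$ with $N$ fixed.
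\end{remark}

The proof follows a weighted mass $Z(t,y)$ of the population ahead of the front. The sine weight is that of \cite{BBS}. We continue it by the traveling wave with a cutoff, which served as a comparison function in \cite{MMQ}. This wave solves the log-Laplace equation of the superprocess, so the exponential martingales used for compact support properties \cite{Tribe} apply to it. Their drift comes only from the neighborhood of the front, where the noise is negligible. We compute that drift by matching a linear Dirichlet problem with the wave, in the spirit of \cite{HNRR}. The main new estimate is Lemma \ref{lem:modulus}. By cutting the weight off at a distance that depends on the scale, it gives strong compactness of $Z$ in every dimension.

Section 2 treats the wave and the region where the equation is nearly deterministic. Section 3 proves the results above from an a priori bound, Lemma \ref{lem:apriori}, which is established in Section 4.

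\section{Some results on the KPP equation}

The letters $C,c$ denote positive constants that do not depend on $N$, and $\langle y\rangle=(1+|y|^2)^{1/2}$. For a large parameter $L$ put
$$
\omega=\pi/L,\qquad \gamma=\sqrt{1-\omega^2},\qquad \mu=2\gamma,\qquad \cL f=f''-\mu f'+f .
$$

\begin{lemma}\label{lem:wave}
For large $L$ there are a number $\ell=L-b+o(1)$, continuous in $L$, and a solution $W$ of $W''+\mu W'+W-W^2=0$ on $(-\infty,\ell]$ such that
$$
W(-\infty)=1,\qquad W(\ell)=0,\qquad -W'(\ell)=p:=e^{-\gamma\ell},\qquad -W'\ge W(1-W)/3 .
$$
As $L\to\infty$, $W\to w$ locally uniformly. The function $V=e^{\gamma x}W$ satisfies $|V'|+|V''|\le C$ and
\begin{equation}\label{V}
V(x)=\omega^{-1}\sin\omega(\ell-x)+O(e^{-x/2}),\qquad 0\le x\le\ell .
\end{equation}
\end{lemma}
\pf Follow the branch of the unstable manifold of $(W,W')=(1,0)$ on which $W$ decreases, normalized for now by $W(0)=1/2$. Near $-\infty$, $1-W$ grows at the exponential rate $\sqrt{1+\gamma^2}-\gamma>1/3$, so $-W'-W(1-W)/3$ is positive there. At a zero of this function with $0<W<1$, its derivative would be $-W'\,(3-\mu+(1-2W)/3)>0$. Hence it stays positive while $W>0$. Since $\mu<2$, the origin is a focus, and $W$ vanishes at a finite point $\ell$ with $W'(\ell)<0$. The unstable manifold depends continuously on $\mu$. Thus $W$ converges in $C^1_{\rm loc}$ to a translate of $w$, and $\ell\to\infty$.

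We have $V''+\omega^2V=WV$, and $W\le Ce^{-x/3}$ on $[0,\ell]$. Variation of constants from $0$ and Gronwall's inequality give $V\le C(1+x)$ and $|V'|\le C$ on $[0,\ell]$. So $WV\le C(1+x)^2e^{-\gamma x}$ there. With $S=-V'(\ell)$, variation of constants from $\ell$ gives
$$
V(x)=S\omega^{-1}\sin\omega(\ell-x)+\int_x^\ell\omega^{-1}\sin\big(\omega(x'-x)\big)\,WV(x')\,dx' .
$$
The integral and its derivative are $O(e^{-x/2})$, and they converge as $L\to\infty$ by dominated convergence. The first term therefore converges in $C^1_{\rm loc}$ to the asymptote $S_0(x+b_0)$ of $\lim V$, where $S_0>0$. It follows that $S\to S_0$ and that $\ell+b_0$ is within $o(1)$ of an odd multiple of $L$. This multiple is $L$, because $V>0$ on $[0,\ell)$. Translating $W$ by the bounded amount $\gamma^{-1}\log S$ makes $S=1$, and turns the limit into $w$ and $b_0$ into $b$. \done

In the limit, the same argument gives $(e^xw)'=1+O(e^{-x/2})$. Since $(e^xw(x-r))''=e^xw(x-r)^2$, integration by parts yields
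\begin{equation}\label{flux}
w(-r)-\int_0^\infty w(x-r)^2\,xe^x\,dx=e^r(b-r),\qquad r\in\R .
\end{equation}

For $x\ge0$ define
$$
\Phi(x)=W(\ell-x),\qquad \varphi(x)=V(\ell-x),\qquad g(x)=e^{\gamma x}\varphi(x)=\Phi(x)/p ,
$$
and set all three equal to $0$ for $x<0$. Then
\begin{equation}\label{Phi}
\cL\Phi=\Phi^2+p\,\delta_0,\qquad \varphi''+\omega^2\varphi=\Phi\varphi+\delta_0 .
\end{equation}
The second equation gives $\varphi(x)=\omega^{-1}\sin\omega x+\int_0^x\omega^{-1}\sin(\omega(x-x'))\Phi\varphi\,dx'$. Together with Lemma \ref{lem:wave}, this yields the following facts.
\begin{itemize}
\item[(a)] On $[0,L]$ we have $0\le\varphi-\omega^{-1}\sin\omega x\le Ce^{-(L-x)/2}$ and $\varphi\asymp\min\{x,1+L-x\}$.
\item[(b)] On $(0,L/2]$, $\varphi$ is increasing, $|\varphi''|\le C/L$ and $\Phi\le e^{-L/3}$. On $[L-2,\infty)$, $\Phi\ge c$.
\item[(c)] On $(0,\infty)$ we have $\Phi'\ge\Phi(1-\Phi)/3$ and $|\Phi''|\le2\Phi'$. On $[1,\infty)$, $\Phi'\le C\Phi$.
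\end{itemize}

For large $N$ we choose $L$, by the intermediate value theorem, so that
$$
Np=\eps^{d+2},\qquad\mbox{where }\ \eps^2=2\pi^2/L^3 .
$$
Then $L=\log N+\frac{d+2}2(3\log\log N-\log(2\pi^2))+b+o(1)$. As $\mu=2-\pi^2/L^2+O(L^{-4})$, we obtain
\begin{equation}\label{match}
\eps/\eps_N\to1,\qquad c_N=\mu+\beta\eps^2+o(\eps^2),\qquad \beta:=b+\gamma_E-1 .
\end{equation}
We also write $\lambda=\log L$ and $\tau=\eps^2L^2=2\pi^2/L$. From now on we work with
$$
u(t,x,y)=U(t/\eps^2,\;x+\mu t/\eps^2,\;y/\eps),\qquad v=e^{\gamma x}u,\qquad y\in\eps\Z^d .
$$
On $\eps\Z^d$, $\int dy$ means $\eps^d\sum_y$, and $\Delta_\eps$ is the rescaled lattice Laplacian. Let $P_t$ be its semigroup and $P_t(y)$ its kernel with respect to $dy$. We use the standard random walk estimates
\begin{equation}\label{kernel}
P_t(y)\le C(t\vee\eps^2)^{-d/2}e^{-3|y|/\sqrt r},\qquad \int P_t(y)e^{3|y|/\sqrt r}dy\le C\qquad(\eps^2\le r,\ t\le Cr),
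\end{equation}
and $\int|P_t(y+z)-P_t(y)|e^{R|y|}dy\le C|z|/\sqrt t$ for fixed $R$, $\eps^2\le t\le1$ and $|z|\le1$.

Since $u(1-u)\le u$ and $u(0,x,y)\le Ce^{-x/2}$, we have
\begin{equation}\label{mean}
\E u(t,x,y)\le\min\{1,\,Ce^{t/\eps^2-x/2}\}.
\end{equation}
Let $f(t,x,y)$ be a test function that vanishes on a left half-line in $x$, is continuous and piecewise smooth with bounded derivatives, and decays exponentially in $y$. By \eqref{mean} and mollification, the weak form of \eqref{model} applies to $f$. For $F_t=\eps^2p^{-1}\iint uf\,dx\,dy$ it reads
\begin{equation}\label{ito}
\begin{aligned}
dF_t&=p^{-1}\iint\Big(u\big[\eps^2(\partial_t+\Delta_\eps)f+\cL f\big]-u^2f\Big)dx\,dy\,dt+dM_t,\\
d\langle M\rangle_t&=2p^{-1}\iint u(1-u)f^2\,dx\,dy\,dt .
\end{aligned}
\end{equation}
Here $M$ is a continuous martingale, and kinks of $f$ in $x$ contribute point masses to $\cL f$. In particular, for compactly supported $k=k(x)$, the field $Z[k](t,y)=\eps^2\int vk\,dx$ satisfies
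\begin{equation}\label{itok}
dZ[k]=\Big(\Delta_\eps Z[k]+\int v\,(k''+\omega^2k-uk)\,dx\Big)dt+dM[k].
\end{equation}
The martingale $\iint f\,dM[k]\,dy$ has quadratic variation $\iint f^2\,\Sigma[k]\,dy\,dt$, where
\begin{equation}\label{Sigma}
\Sigma[k]\le2p\int e^{\gamma x}vk^2\,dx .
\end{equation}

Let $\chi_B(x)$ be a translate of a fixed smooth decreasing function, equal to $1$ for $x\le L-B-1$ and to $0$ for $x\ge L-B$. For $n\ge1$ and $2\le B\le\lambda^2$ put
$$
k_{n,B}(x)=\omega^{-1}\sin(n\omega x)\chi_B(x)\one_{x>0},\qquad Z_{n,B}=Z[k_{n,B}],\qquad Z_n=Z_{n,\lambda^2}.
$$
By (a), $|k_{n,B}|\le n\varphi$.

We next separate off the noise. In the original time $s=t/\eps^2$, let ${\bf P}_s$ be the semigroup of $\partial_x^2+\mu\partial_x+\eps^2\Delta_\eps$, and set
$$
\bar u(s)=e^{-s}{\bf P}_su(0)+\int_0^se^{-(s-s')}{\bf P}_{s-s'}(2u-u^2)(s')\,ds',\qquad \eta=u-\bar u .
$$
Then $0\le\bar u\le1$. As a function of $t$, $\bar v=e^{\gamma x}\bar u$ solves
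\begin{equation}\label{barv}
\eps^2(\partial_t-\Delta_\eps)\bar v=\bar v_{xx}+\omega^2\bar v+e^{\gamma x}(2\eta-u^2).
\end{equation}

\begin{lemma}\label{lem:noise}
Let $\sigma_0$ be the first time $t$ at which $|\eta|>N^{-2/5}$ somewhere in $\{x\ge-L^2,\ |y|\le L^6\}$. Then $\P(\sigma_0\le T)\to0$ for every $T$.
\end{lemma}
\pf The field $\eta$ is the stochastic convolution of $\sqrt{2u(1-u)/N}\,\dot{\mathcal W}$ with the kernel of $e^{-s}{\bf P}_s$. This kernel is bounded and $1/4$-H\"older in $(s,x)$ as an $L^2$-valued function. Fix $y$, and let $z,z'$ lie in a unit square with corner $(s,x)$. The Burkholder inequality, the bound $u\le1$ and \eqref{mean} give
$$
\E|\eta(z)-\eta(z')|^{20}\le CN^{-10}|z-z'|^{9/2}\min\{1,e^{s-x/2}\},
$$
and the same bound for $\E|\eta(z)|^{20}$ without the factor $|z-z'|^{9/2}$. By Kolmogorov's criterion, $|\eta|$ exceeds $N^{-2/5}$ on the square with probability at most $CN^{-2}\min\{1,e^{s-x/2}\}$. The sum over all relevant squares and sites is at most $N^{-2}L^C$. \done

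Up to time $\sigma_0$ we have $|e^{\gamma x}\eta|\le N^{-1/20}$ for $-L^2\le x\le L/3$ and $|y|\le L^6$. The next two lemmas are deterministic consequences of this bound and \eqref{barv}.

\begin{lemma}\label{lem:rep}
There are functions $c_n$ on $[0,1]\times[0,1/4]$ with
$$
|c_n(h,\cdot)|\le Cn^{-3}h^{d/2},\qquad x\int_0^1c_1(h,x/L)\,dh=\omega^{-1}\sin\omega x,
$$
such that, for $t\le\sigma_0$, $0\le x\le L/4$ and $|y|\le L^5$,
$$
v(t,x,y)=\frac x\tau\int_0^{\tau\wedge t}\sum_{n\ge1}c_n\Big(\frac h\tau,\frac xL\Big)P_hZ_n(t-h)(y)\,dh-\Lambda+O(1+x\one_{t<\tau}),
$$
where
$$
0\le\Lambda\le C\int_0^{L/3}x'e^{\gamma x'}\sup_{h\le\tau\wedge t}P_h\big[u(t-h,x',\cdot)^2\big](y)\,dx' .
$$
\end{lemma}
\pf Let $G_s(x,x')$ be the Dirichlet heat kernel of $\partial^2+\omega^2$ on $(0,\infty)$, extended to be odd in $x$ and in $x'$. Let $0\le\chi\le1$ be smooth, even in its second variable, equal to $1$ on $[0,\frac12]\times[-0.3,0.3]$ and compactly supported in $[0,1)\times(-\frac13,\frac13)$. Put
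$$
k(s,x')=G_s(x,x')\chi(s/L^2,x'/L),\qquad \mathcal K=(\partial_{x'}^2+\omega^2-\partial_s)k .
$$
Differentiate $\int_0^\infty k(s,x')P_{\eps^2s}\bar v(t-\eps^2s,x',\cdot)(y)\,dx'$ in $s$, use \eqref{barv}, and integrate over $0<s<L^2\wedge(t/\eps^2)$. This writes $\bar v(t,x,y)$ as a sum of four terms.

The boundary term at $x'=0$ is $O(1)$, because $\bar v\le1$ there and $0\le\int\partial_{x'}k(s,0)\,ds\le C$. The initial term occurs only if $t<\tau$. It is $O(1+x)$, because $v(0,x',\cdot)\le C(1+x')$. The source term equals $-\Lambda+o(1)$, and the bound on $\Lambda$ follows from $\int k\,ds\le Cx'$. Sites with $|y'|>L^6$, where we only know $|\eta|\le1$, are negligible by \eqref{kernel}.

The last term is the integral of $P_{\eps^2s}\bar v$ against $\mathcal K$, and in it we may replace $\bar v$ by $v$ at a cost $o(1)$. The function $\mathcal K$ vanishes where $\chi$ is locally constant, so scaling gives $\mathcal K=xL^{-4}\mathcal K^0(s/L^2,x/L,x'/L)$. Here $\mathcal K^0$ is smooth and independent of $L$. It is odd in its last variable, vanishes when that variable exceeds $1/3$, and vanishes to infinite order at time $0$. Expand it on $[0,1]$ as $2\pi\sum_nc_n\sin(n\pi\,\cdot)$. As $\mathcal K=\mathcal K\chi_{\lambda^2}$ and $\omega/\eps^2=L^2/(2\pi)$, this gives the stated formula and the bound on $c_n$. The identity for $c_1$ follows by applying the same computation to the stationary solution $\omega^{-1}\sin\omega x$ of the linear equation. \done

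\begin{lemma}\label{lem:comp}
Let $K=L^{1/4}$, $|r|\le K$, $\tau\le t\le\sigma_0$ and $|y|\le L^5$. Suppose that $u(t',K,y')\le W(K-r)$ whenever $t-\tau\le t'\le t$ and $|y'-y|\le\sqrt\tau$. Then
$$
u(t,x,y)\le W(x-r)+Ce^{-K/3},\qquad -K/2\le x\le K .
$$
If the hypothesis holds with $\ge$, then $u(t,x,y)\ge W(x-r)-Ce^{-K/3}$ on the same interval.
\end{lemma}
\pf For $|x|\le K$ and $|y'|\le L^6$, the difference $z=\bar v-e^{\gamma x}W(x-r)$ satisfies
$$
\eps^2(\partial_t-\Delta_\eps)z=z_{xx}+\big(\omega^2-u-W(x-r)\big)z+O(N^{-1/20}).
$$
Apply the Feynman--Kac formula in the original time. Stop when the Brownian motion reaches $\pm K$, when the random walk has moved by $L$ lattice units, or at time $L^{3/2}$. The Feynman--Kac weight lies in $(0,2]$. On exit through $K$ we have $z\le N^{-1/20}$. On exit through $-K$ we have $|z|\le Ce^{-\gamma K}$. The other exits have probability at most $Ce^{-c\sqrt L}$, and $|z|\le Ce^K$ there. Hence $z(t,x,y)\le Ce^{-\gamma K}$, which gives the upper bound. The lower bound is proved in the same way. \done

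\section{Proof of main results}

For $a\in\R$ define the following functions of $(t,y)$, with $u$ evaluated at $(t,a+x,y)$ inside the integrals:
$$
Z^a=\eps^2\int ug\,dx,\qquad I^a=u(t,a,y),\qquad D^a=\int u^2g\,dx,\qquad Q^a=\int ug\Phi\,dx .
$$
We omit the superscript when $a=0$. By (a), $|Z_{n,B}|\le nZ$. Also $Z(0,\cdot)$ is bounded, and
\begin{equation}\label{Z0}
Z(0,y)=(1+o(1))\,e^{h_0(y)}\eps^2\int_0^Lx\,\omega^{-1}\sin\omega x\,dx\longrightarrow2e^{h_0(y)}
\end{equation}
locally uniformly. Given a weight $\rho(y)=e^{-R\langle y\rangle}$ and a stopping time $\sigma$, we write
$$
\|G\|=\E\int_0^\sigma\!\!\int|G(t,y)|\rho(y)\,dy\,dt .
$$
The following a priori bound is proved in Section 4.

\begin{lemma}\label{lem:apriori}
For every $T$ there are constants $R$ and $C$ with the following property. For each large $A$ there are a constant $C_A$ and, for all large $N$, a stopping time $\sigma\le T\wedge\sigma_0$, such that $\P(\sigma<T)\le Ce^{-A/2}+o(1)$ and:
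\begin{itemize}
\item[(1)] $\int Z(t,y)\rho(y)\,dy\le C_A$ for $t\le\sigma$, and $\|D\|+\|Q\|\le C_A$;
\item[(2)] $u(t,x,y)\le N^{-1/5}$ for $t\le\sigma$, $x\ge L/4$ and $|y|\le L^4$;
\item[(3)] $\E\int_0^\sigma\int_{|y|\le r}Q^a\,dy\,dt\le Ce^{-A/2}$ for every fixed $r$ and every $a\ge C(A+r)$.
\end{itemize}
\end{lemma}

In Subsections 3.1 and 3.2 we fix $T$, $A$ and this $\sigma$. Constants may depend on $T$ and $A$.

\subsection{Regularity of the weighted mass}

Put $g_*(x)=e^{\gamma x}\one_{0\le x\le L-2}+g(x)\one_{x>L-2}$ and $J(t,y)=\eps^2\int ug_*\,dx$. This quantity will bound the errors made when the weight $g$ is shifted, differentiated or cut off. Note that $J(0,\cdot)\le C/L$.

\begin{lemma}\label{lem:green}
For $0\le x_0\le L-2$ we have $\|v(\cdot,x_0,\cdot)\|\le C(1+\min\{x_0,L-x_0\})$. Moreover $\|J\|\le C/L$.
\end{lemma}
\pf The case $x_0=0$ is trivial. For $x_0>0$ and $x\in[0,L]$ let
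$$
k(x)=-\pi^{-1}\sin(\omega x_0)\,x\cos\omega x-\omega^{-1}\sin(\omega(x-x_0))\one_{x>x_0}.
$$
Then $k(0)=k(L)=0$ and $|k'|\le C$, so $|k|\le C\varphi$. On $(0,L)$,
$$
k''+\omega^2k=\tfrac2L\sin(\omega x_0)\sin\omega x-\delta_{x_0}.
$$
Apply \eqref{itok} to $k\chi_0\one_{x>0}$, integrate against $\rho$ up to time $\sigma$, and take expectations. We have $|Z[k\chi_0\one_{x>0}]|\le CZ$ and $|\Delta_\eps\rho|\le C\rho$. The kink at $0$ contributes $O(I)=O(1)$ and the nonlinear term $O(D)$. The derivatives of $\chi_0$ contribute $O(Q)$, by (a) and (b). The martingale has mean zero, since $\Sigma\le CQ$ by \eqref{Sigma}. Finally,
$$
\tfrac2L\sin(\omega x_0)\int_0^Lv\sin\omega x\,dx\le\omega^{-1}\sin(\omega x_0)\,Z .
$$
The first assertion now follows from Lemma \ref{lem:apriori}(1). Integrating it over $x_0$, and using $\int_{L-2}^\infty ug\,dx\le CQ$, gives $\|J\|\le C\eps^2L^2\le C/L$. \done

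\begin{lemma}\label{lem:modulus}
For $n\ge2$, $0\le h\le1/2$, $z\in\eps\Z^d$ with $|z|\le1/2$, and $\vartheta\ge1$,
\begin{align}
&\|Z-Z_1\|\le CL^{-1/2},\qquad \|Z_n\|\le CnL^{-1/2},\label{modes}\\
&\big\|\one_{t\ge h}\big(Z(t,y)-Z(t-h,y+z)\big)\big\|\le C\big(h^{1/4}+|z|^{1/2}+L^{-1/2}\big),\label{modulus}\\
&\E\int_0^\sigma\!\!\int(\rho Z-\vartheta)_+\,dy\,dt\le C\big(\vartheta^{-1/d}+L^{-1/2}\big).\label{tail}
\end{align}
\end{lemma}
\pf {\bf Step 1.} Since $\omega^2/\eps^2=L/2$, equation \eqref{itok} gives, for all $n\ge1$,
$$
dZ_{n,B}=\big(\Delta_\eps-\tfrac12(n^2-1)L\big)Z_{n,B}\,dt+S_{n,B}\,dt+dM[k_{n,B}],
$$
where $|S_{n,B}|\le n(I+D)+CnB\int_{L-B-1}^{L-B}v\,dx$. In \eqref{Sigma} we have $pe^{\gamma x}\le Ce^{-\gamma(L-x)}$ and $|k_{n,B}|\le n(L-x)$. By (a), $0\le Z-Z_{1,B}\le CBJ$. Lemma \ref{lem:green} therefore yields
\begin{equation}\label{three}
\|S_{n,B}\|\le CnB^2,\qquad \|\Sigma[k_{n,B}]\|\le Cn^2e^{-B/2},\qquad \|Z-Z_{1,B}\|\le CB/L .
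\end{equation}
Thus moving the cutoff back by $B$ makes the martingale exponentially small, while the drift grows only polynomially.

Consider a stochastic convolution of $dM[k_{n,B}]$ with $P_{t-s}$, or with a smaller kernel, over times with $t-s\ge\delta'$. By It\^o's isometry for the stopped integral, \eqref{kernel} and the Cauchy--Schwarz inequality, its norm is at most
\begin{equation}\label{conv}
Cn\,e^{-B/4}(\delta'\vee\eps^2)^{-d/4}.
\end{equation}
Take $B=\lambda^2$ and $\delta'=0$. For $n\ge2$, Duhamel's formula gives $\|Z_n\|\le Cn\lambda^4/L$. With \eqref{three}, this proves \eqref{modes}.

{\bf Step 2.} Let $\cT_\delta G(t)=P_{\delta\wedge t}G((t-\delta)_+)$. Then $\|\cT_\delta G\|\le C\|G\|+C\int|G(0)|\rho\,dy$. For $0\le\delta'<\delta\le1/2$, Duhamel's formula reads
$$
\cT_{\delta'}Z_{1,B}(t)-\cT_\delta Z_{1,B}(t)=\int_{(t-\delta)_+}^{(t-\delta')_+}P_{t-s}\big(S_{1,B}\,ds+dM[k_{1,B}]\big).
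$$
By \eqref{three} and \eqref{conv},
$$
\|\cT_{\delta'}Z-\cT_\delta Z\|\le C\big(B/L+\delta B^2+e^{-B/4}(\delta'\vee\eps^2)^{-d/4}\big).
$$
If $\delta\ge1/L$, take $\delta'=\delta/2$ and $B=(d+4)\log(1/\delta)$. The bound is then $C(\delta^{1/2}+\lambda/L)$. If $\delta<1/L$, take $\delta'=0$ and $B=\lambda^2$. The bound is then $C\lambda^4/L$. Summing over the $O(\lambda)$ dyadic scales gives
\begin{equation}\label{key}
\|Z-\cT_\delta Z\|\le C(\delta^{1/2}+L^{-1/2}),\qquad 0\le\delta\le1/2 .
\end{equation}

{\bf Step 3.} For $t\le\sigma$, Lemma \ref{lem:apriori}(1) and \eqref{kernel} give $\rho\,\cT_\delta Z\le C\delta^{-d/2}$. Choosing $\delta$ so that the right side equals $\vartheta$ proves \eqref{tail} for large $\vartheta$. For bounded $\vartheta$ it is trivial.

Translating $\cT_\delta Z$ by $z$ changes it by at most $C(|z|/\sqrt\delta+\delta)$ in norm. Taking $\delta=|z|$ in \eqref{key} proves \eqref{modulus} for $h=0$. For $|z|>1/2$ we have the trivial bound $Ce^{R|z|}$. Averaging over $z$ with the kernel $P_h$ gives $\|P_hZ-Z\|\le C(h^{1/4}+L^{-1/2})$. Combining this with \eqref{key} for $\delta=h$ gives \eqref{modulus} in general. \done

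\subsection{The shape of the front}

Define
$$
\cA G(t,y)=\tau^{-1-d/2}\int_0^t\!\!\int e^{-h/\tau-|z|/\sqrt\tau}G(t-h,y+z)\,dz\,dh,\qquad \bar Z=1+\cA Z .
$$
Then $\|\cA G\|\le C\|G\|$, and for $G\ge0$ and $0\le h\le t$,
\begin{equation}\label{harnack}
\cA G(t-h,y+z)\le e^{h/\tau+|z|/\sqrt\tau}\cA G(t,y).
\end{equation}
By Jensen's inequality, \eqref{tail} also holds for $\cA Z$. For $t\le\sigma$ and $y$ in a compact set $\mathcal C$, both $Z$ and $\bar Z$ are at most $L^C$. Summing \eqref{tail} over dyadic levels up to $L^C$, we get
\begin{equation}\label{ui}
\lim_{\vartheta\to\infty}\limsup_{N\to\infty}\big\|\one_{\mathcal C}\,G\log^2(2+G)\one_{G>\vartheta}\big\|=0\qquad\mbox{for }G=Z\mbox{ and }G=\bar Z .
\end{equation}

Let $H(t,y)=\sup\{x:u(t,x,y)\ge w(0)\}$. In this subsection, convergence in measure refers to the finite measure $\one_{t\le\sigma}\rho(y)\,dy\,dt\,d\P$.

\begin{proposition}\label{prop:local}
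For every $X$, $\sup_{|x|\le X}|u(t,x,y)-w(x-\log Z(t,y))|\to0$ in measure. For every compact set $\mathcal C$ and every bounded function $a=a(y)$,
$$
\|\one_{\mathcal C}(e^H-Z)\|\to0,\qquad
\big\|\one_{\mathcal C}\big(D^a-I^a-e^{-a}Z\,[\log(e^{-a}Z)-b]\big)\big\|\to0 .
$$
\end{proposition}
\pf In Lemma \ref{lem:rep}, discard $-\Lambda$ and use $|Z_n|\le nZ$. By \eqref{kernel}, $(h/\tau)^{d/2}P_h(z)\le C\tau^{-d/2}e^{-|z|/\sqrt\tau}$ for $h\le\tau$. Together with Lemma \ref{lem:apriori}(2), this gives, for $t\le\sigma$ and $|y|\le L^4$,
\begin{equation}\label{upper}
u\le C\bar Z\,(1+x)e^{-\gamma x}\quad(0\le x\le L/4),\qquad u\le N^{-1/5}\quad(x\ge L/4).
\end{equation}
Insert this into the bound for $\Lambda$. By \eqref{harnack} and \eqref{kernel}, we get $\Lambda\le C\bar Z(t,y)^2$ for $|y|\le L^3+1$. The sites with $|y'|>L^4$ are again negligible.

Fix $(t,y)$ with $2\tau\le t\le\sigma$ and $|y|\le L^3$, and treat $\alpha=Z(t,y)$ as a constant. Let $K=L^{1/4}$ and
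$$
\mathcal E(t,y)=\cA\Big[|Z_1-\alpha|+\sum_{n\ge2}n^{-3}|Z_n|\Big](t,y)+\frac{\bar Z(t,y)^2}K .
$$
By \eqref{modes} and \eqref{modulus}, $\mathcal E\to0$ in measure. Lemma \ref{lem:rep} and \eqref{harnack} show that
$$
|v(t',K,y')-\alpha\,\omega^{-1}\sin\omega K|\le CK\mathcal E(t,y)\qquad\mbox{for }t-\tau\le t'\le t,\ |y'-y|\le\sqrt\tau .
$$
On the other hand, \eqref{V} gives $e^{\gamma K}W(K-r)=(1+o(1))Ke^r$ uniformly for bounded $r$.

Fix $\delta>0$, and suppose that $\alpha\le1/\delta$ and $C\mathcal E\le\delta/2$. For large $N$, Lemma \ref{lem:comp} then gives the upper bound with $r=\log(\alpha+\delta)$. If $\alpha\ge2\delta$, it also gives the lower bound with $r=\log(\alpha-\delta)$. Since $W\to w$ and $\delta$ is arbitrary, the first assertion follows. The same bounds, with \eqref{upper} for $x\ge K$, show that $e^H-Z\to0$ in measure. Moreover \eqref{upper} gives $e^H\le C\bar Z\log(2+\bar Z)$, so \eqref{ui} yields the second assertion.

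For bounded $a$ we have $Z^a\le C(1+Z)$. By \eqref{upper} and $u\le1$,
$$
D^a\le C\bar Z\log^2(2+\bar Z)+N^{-1/6}Z^a .
$$
The part of $D^a$ coming from $x\ge X$ is at most $C\bar Z^2e^{-X/2}+N^{-1/6}Z^a$, and $g(x)\to xe^x$ locally uniformly. The first assertion and \eqref{flux}, with $r=\log Z-a$, now give the last assertion in measure. By \eqref{ui} it holds in norm. \done

\subsection{The limit equation}

\noindent\textbf{Proof of Proposition \ref{prop:unique}:}
We truncate the large jumps at a level depending on the position, as in \cite{Chong}. Fix $T$ and $\kappa\ge1$. Let $\xi^\kappa$ be $\xi$ with the atoms satisfying $z>\kappa\langle y\rangle^{d+1}$ removed. The first time $\tau_\kappa$ of such an atom is exponential with rate at most $C/\kappa$. The noise $\xi^\kappa$ is a compensated Poisson integral plus the drift $\log(\kappa\langle y\rangle^{d+1})\,dy\,dt$. With $G_t$ the heat kernel on $\R^d$, put
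$$
\mathcal JY(t,y)=\int_0^t\!\!\int G_{t-s}(y-y')Y(s,y')\,\xi^\kappa(ds,dy'),\qquad
n_R(Y,t)=\E\int e^{-R|y|}|Y(t,y)|^q\,dy .
$$
We have $\int_0^{\kappa\langle y\rangle^{d+1}}z^{q-2}dz\le C\langle y\rangle^{1/2}$ and $\int G_t^q\,dy=Ct^{-1/8}$. Apply the Burkholder inequality to the compensated part, using $q\le2$, and Jensen's inequality to the drift. For $t\le T$, $0<\delta\le1$ and $R$ in a bounded set, we get
$$
n_{R+\delta}(\mathcal JY,t)\le C\delta^{-1/2}\int_0^t(t-s)^{-1/8}n_R(Y,s)\,ds .
$$
Iterating $k$ times with $\delta=1/k$ gives
\begin{equation}\label{picard}
\int_0^Tn_{R+1}(\mathcal J^kY,t)\,dt\le\frac{C^kk^{k/2}}{\Gamma(1+7k/8)}\int_0^Tn_R(Y,t)\,dt ,
\end{equation}
and the coefficient decays faster than any exponential.

Let $\cZ$ be a solution. Let $\varsigma$ be the minimum of $T$, $\tau_\kappa$ and the time at which the integral in \eqref{class} reaches $\kappa$. Put $Y=\cZ\one_{t\le\varsigma}$ and $Y_0(t,\cdot)=G_t*\cZ_0$. By the stochastic Fubini theorem, $\cZ-Y_0-\mathcal JY$ is a weak solution of the heat equation on $[0,\varsigma)$ with zero initial value. It is integrable against an exponential weight, so it vanishes. Iterating, we find that $\cZ=\sum_{i<k}\mathcal J^iY_0+\mathcal J^kY$ almost everywhere on $\{t<\varsigma\}$. By \eqref{picard}, $\cZ=\sum_{i\ge0}\mathcal J^iY_0$ there. This series depends only on $\Pi$, $\kappa$ and $\cZ_0$, and $\P(\varsigma=T)\to1$ as $\kappa\to\infty$. \done

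For $f\in C_c^\infty(\R^d)$ with $f\ge0$, and a function $Z\ge0$, put
$$
\cG_f(Z)=\int\Big(fZ\,[\log(fZ)-b]-Z\Delta f\Big)dy .
$$

\begin{lemma}\label{lem:mart}
For every such $f$ and every $T$ there are continuous processes $X^N$ with values in $[0,1]$, and adapted processes $\Theta^N$, such that $X^N_t-\int_0^tX^N_s\Theta^N_s\,ds$ is a local martingale, $X^N_0\to e^{-\langle2e^{h_0},f\rangle}$, and
$$
\int_0^T\Big(\big|X^N_t-e^{-\langle Z_t,f\rangle}\big|+\big|\Theta^N_t-\cG_f(Z_t)\big|\Big)dt\longrightarrow0\quad\mbox{in probability.}
$$
\end{lemma}
\pf Let $\chi\in C_c^\infty(\R^d)$ satisfy $0\le\chi\le1$ and $\chi=1$ on the support of $f$. Let $\mathcal C$ be a closed ball that contains the support of $\chi$ in its interior. For $0<\delta<1$ put $a=-\log(f+\delta)$ and $f_\delta=\chi e^{-a}=f+\delta\chi$. Apply \eqref{ito} to $\chi(y)\Phi(x-a(y))$, so that $F_t=\int\chi Z^a\,dy$. By \eqref{Phi} and It\^o's formula, $X=e^{-F}$ has drift $X\Theta$, where
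\begin{align*}
\Theta={}&\int\chi\,(D^a-I^a)\,dy-\eps^2\iint u\,\Delta_\eps\big[\chi\,g(x-a)\big]dx\,dy\\
&-\int\chi(1-\chi)Q^a\,dy-\iint\chi^2u^2\,(g\Phi)(x-a)\,dx\,dy .
\end{align*}
We first let $N\to\infty$ with $\delta$ fixed, and work up to the time $\sigma$ of Lemma \ref{lem:apriori}. Proposition \ref{prop:local} handles the first term.

For $x\ge1+\sup|a|$ and $i=0,1,2$, the bounds $|\varphi'|+|\varphi''|\le C$ and (c) give
$$
g^{(i)}(x-a)=e^{-a}g(x)+O(g_*(x)).
$$
A second difference is an average of second derivatives. So for these $x$,
$$
\Delta_\eps\big[\chi\,g(x-a)\big]=g(x)\Delta f_\delta+O\big(g_*(x)+\eps g(x)\big)\one_{\mathcal C}.
$$
The remaining values of $x$ that matter lie in a bounded interval. There $\chi g(x-a)$ is Lipschitz in $y$, and the left side is $O(1/\eps)$. Hence the second term of $\Theta$ equals
$$
-\int Z\Delta f_\delta\,dy+O\Big(\int_{\mathcal C}(J+\eps Z+\eps)\,dy\Big),
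$$
and $F_t-\langle Z_t,f_\delta\rangle$ obeys the same error bound. These errors vanish by Lemma \ref{lem:green}. Splitting at $x=L/3$ and using Lemma \ref{lem:apriori}(2), we see that the fourth term is at most $N^{-1/6}\int_{\mathcal C}(1+Z)\,dy$ in absolute value.

Now let $\delta\to0$. In the third term $a=\log(1/\delta)$ on the support of $\chi(1-\chi)$. Apply Lemma \ref{lem:apriori}(3) with a parameter $A$ that tends to infinity as $\delta\to0$. It shows that the time integral of this term is small in probability, for small $\delta$ and all large $N$. The main terms obtained above differ from $\cG_f(Z)$ by at most $C\delta^{1/2}\int_{\mathcal C}(1+Z\log(2+Z))\,dy$, and the time integral of this last integral is tight by \eqref{ui}. Since $\P(\sigma<T)$ can be made arbitrarily small, the lemma follows from \eqref{Z0} by letting $\delta=\delta_N\to0$ slowly enough. \done

\noindent\textbf{Proof of Theorems \ref{thm:main} and \ref{thm:profile}:}
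{\bf Step 1: tightness.} Extend $Z$ to $y\in\R^d$ as a step function. By \eqref{modulus}, on each compact set $Z\one_{t\le\sigma}$ is within $C(\delta^{1/4}+L^{-1/2})$, in mean $L^1$ distance, of its mollification at scale $\delta$. For fixed $\delta$ the mollified fields lie in a compact set. Since $\P(\sigma<T)$ can be made small, every sequence $N\to\infty$ has a subsequence along which $Z$ converges in law in $L^1_{\rm loc}$. Call the limit $\widetilde Z$.

By Lemma \ref{lem:apriori}(1), $\int\widetilde Z_t\rho\,dy$ is almost surely essentially bounded on $[0,T]$. By \eqref{tail}, Fatou's lemma and $q-1<1/d$, we have $\int_0^T\!\int(\rho\widetilde Z)^q\,dy\,dt<\infty$ almost surely. Both statements are obtained first with probability at least $1-Ce^{-A/2}$, and then $A\to\infty$. So $\widetilde Z$ satisfies \eqref{class}.

{\bf Step 2: the martingale problem.} Fix $f\ge0$ and a ball $\mathcal C$ containing its support. Put $\Gamma_t=\int_0^t\!\int_{\mathcal C}(1+Z\log(2+Z))\,dy\,ds$, so that $|\cG_f(Z_t)|\le C\dot\Gamma_t$. The process
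$$
X^N_te^{-\Gamma_t}-\int_0^tX^N_se^{-\Gamma_s}(\Theta^N_s-\dot\Gamma_s)\,ds
$$
is a local martingale. Stop it when $\int_0^t|\Theta^N_s-\cG_f(Z_s)|\,ds$ reaches $1$. It is then bounded uniformly in $N$, and the probability of stopping before $T$ tends to $0$. By \eqref{ui}, the functionals $\dot\Gamma$ and $\cG_f(Z)$ converge in law in $L^1(0,T)$, jointly with $Z$. Define $\widetilde\Gamma$ from $\widetilde Z$ in the same way, and let
$$
M^f_t=e^{-\langle\widetilde Z_t,f\rangle-\widetilde\Gamma_t}-\int_0^te^{-\langle\widetilde Z_s,f\rangle-\widetilde\Gamma_s}\big(\cG_f(\widetilde Z_s)\,ds-d\widetilde\Gamma_s\big).
$$
Test the martingale property with bounded continuous functions of the past, and average over the two times. Lemma \ref{lem:mart} then shows that $M^f$ has the martingale property for almost every pair of times, and has mean $e^{-\langle2e^{h_0},f\rangle}$. So it has a c\`adl\`ag version in the usual augmentation of the filtration of $\widetilde Z$.

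Using a countable dense family of functions $f$, we obtain a version of $\widetilde Z$ that is c\`adl\`ag as a measure-valued process. The value of the mean shows that $\widetilde Z_0$ has the Laplace functional of the deterministic measure $2e^{h_0}dy$, so the two are equal. We take a predictable, finite version of the density $\widetilde Z(t,y)$.

{\bf Step 3: construction of the noise.} For ${\rm Re}\,\zeta\ge0$,
$$
\int_0^\infty\big(e^{-z\zeta}-1+z\zeta\one_{z\le1}\big)\frac{dz}{z^2}=\zeta(\log\zeta+\gamma_E-1).
$$
Therefore
\begin{equation}\label{LK}
\cG_f(\widetilde Z)=\iint\big(e^{-zf\widetilde Z}-1+zf\widetilde Z\one_{z\le1}\big)\frac{dz}{z^2}\,dy-\langle\widetilde Z,\Delta f+\beta f\rangle .
\end{equation}
Take $f=\sum_{i\le k}\alpha_if_i$ with $f_i\ge0$. The martingale identity for $M^f$ is analytic in $\alpha$ for ${\rm Re}\,\alpha_i>0$ and continuous up to the boundary, so it holds for imaginary $\alpha$. Removing the factor $e^{-\widetilde\Gamma}$, we find that $e^{-\langle\widetilde Z_t,f\rangle}-\int_0^te^{-\langle\widetilde Z_s,f\rangle}\cG_f(\widetilde Z_s)\,ds$ is a local martingale for all such $f$.

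By \cite[Theorem II.2.42]{JS}, this property says that $(\langle\widetilde Z,f_i\rangle)_{i\le k}$ is a semimartingale whose characteristics are those in the L\'evy--Khintchine formula \eqref{LK}. It has no continuous martingale part. Letting the $f_i$ run through a countable dense family, we see that the compensator of the jump measure of $\widetilde Z$ is the image of $dt\,dy\,z^{-2}dz$ under
$$
(t,y,z)\mapsto\big(t,\,z\widetilde Z(t,y)\delta_y\big),\qquad \widetilde Z(t,y)>0 .
$$
In particular every jump has the form $m\delta_y$. To a jump $m\delta_y$ at time $t$ assign the atom $(t,y,m/\widetilde Z(t,y))$. On an extension of the probability space, add the atoms of an independent copy of $\Pi$ that fall in $\{\widetilde Z=0\}$. The resulting random measure has the deterministic compensator $dt\,dy\,z^{-2}dz$, so it is Poisson \cite[Theorem II.4.8]{JS}. With $\xi$ built from it, the canonical representation of a semimartingale \cite[Theorem II.2.34]{JS} reads
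$$
\langle\widetilde Z_t,f\rangle=\langle2e^{h_0},f\rangle+\int_0^t\langle\widetilde Z_s,\Delta f+\beta f\rangle\,ds+\int_0^t\!\!\int f\widetilde Z\,\xi(ds,dy).
$$
By linearity this holds for all $f\in C_c^\infty(\R^d)$. Hence $\cZ=e^{-\beta t}\widetilde Z$ solves \eqref{SHE} with $\cZ_0=2e^{h_0}$.

{\bf Step 4: conclusion.} By Proposition \ref{prop:unique}, the law of $\cZ$ does not depend on the subsequence. Proposition \ref{prop:local} then shows that $e^{H-\beta t}$ converges in law to $\cZ$ in $L^1_{\rm loc}$. By \eqref{match}, $H_N$ is obtained from $H-(\beta+o(1))t$ by dilating $t$ and $y$ by factors that tend to $1$. Such dilations do not change a limit in $L^1_{\rm loc}$, so Theorem \ref{thm:main} follows. The map $\alpha\mapsto w(x-\log\alpha)$ is uniformly continuous on $[0,\infty)$, locally uniformly in $x$. Hence the first two assertions of Proposition \ref{prop:local} give Theorem \ref{thm:profile}. \done

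\section{Proof of Lemma \ref{lem:apriori}}

We construct a supersolution of the backward log-Laplace equation whose source at $x=0$ is small and summable in $y$.

{\bf Step 1: a stretched wave.} Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $(-\infty,1/4]$ and $\chi=0$ on $[1/2,\infty)$. For $1\le a\le L/8$ put
$$
\Phi_a(x)=\chi(x/L)\,e^{-\gamma a}\Phi(x)+\big(1-\chi(x/L)\big)\Phi(x-a),\qquad \Psi_a=-\partial_a\Phi_a .
$$
Facts (b) and (c) give
\begin{equation}\label{order}
e^{-Ca}\Phi(x)\le\Phi_a(x)\le1,\qquad \Phi(x-a)\le\Phi_a(x),
\end{equation}
as well as $0\le\Psi_a\le C\Phi_a$, $|\partial_a\Psi_a|\le2\Psi_a$, and $\Psi_a\ge\Phi_a/4$ for $x\le L/2$.

For $x>L/2$ we have $\cL\Phi_a=\Phi_a^2$. For $0<x\le L/2$, the quadratic terms in $\cL\Phi_a-\Phi_a^2$ are at most $Ce^{-L/3}\Phi_a$. The derivatives of $\chi$ contribute, on $[L/4,L/2]$ only,
$$
pe^{\gamma(x-a)}\Big(\frac{2\chi'}L\big(\varphi'(x)-\varphi'(x-a)\big)+\frac{\chi''}{L^2}\big(\varphi(x)-\varphi(x-a)\big)\Big)=O(aL^{-3})\Phi_a ,
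$$
because $|\varphi'|\le C$, $|\varphi''|\le C/L$ and $\varphi\asymp L$ there. So there is an absolute constant $C_1$ such that
\begin{equation}\label{stretch}
\cL\Phi_a-\Phi_a^2\le C_1a\,\eps^2\Psi_a+pe^{-\gamma a}\delta_0 .
\end{equation}

{\bf Step 2: the supersolution.} For $t\le T$ let
$$
a(t,y)=e^{(C_1+1)t}\Big(A+\lambda^2\tanh\frac{\langle y\rangle}{\lambda^2}\Big),\qquad
\theta(t,y)=\frac1{1+e^{\langle y\rangle+L^4t-L^5}},\qquad f=\theta\,\Phi_{a(t,y)} .
$$
The first two $y$-derivatives of $a$ are bounded by a constant depending only on $T$ and $d$. Hence $|\Delta_\eps\Phi_a|\le C_T\Psi_a$. Also $\partial_t\Phi_a=-(C_1+1)a\Psi_a$. For $A\ge C_T$, \eqref{stretch} gives
$$
\eps^2(\partial_t+\Delta_\eps)\Phi_a+\cL\Phi_a-\Phi_a^2\le pe^{-\gamma a}\delta_0 .
$$
The first two $y$-derivatives of $\theta$ are $O(\theta(1-\theta))$, and $\partial_t\theta=-L^4\theta(1-\theta)$. So multiplying $\Phi_a$ by $\theta$ creates additional terms whose sum is at most
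$$
\theta(1-\theta)\Phi_a\big(-\eps^2L^4+C_T\eps^2+1\big)\le0
$$
for large $N$. Therefore
$$
\eps^2(\partial_t+\Delta_\eps)f+\cL f-f^2\le p\,\theta e^{-\gamma a}\delta_0 .
$$
By \eqref{ito}, the process $F_t=\eps^2p^{-1}\iint uf\,dx\,dy$ satisfies
\begin{equation}\label{F}
dF=(\mathcal I-\mathcal N-\mathcal D+\mathcal Q)\,dt+dM,\qquad d\langle M\rangle=2\mathcal Q\,dt,
\end{equation}
where $\mathcal N\ge0$ and
$$
\mathcal I=\int\theta e^{-\gamma a}u(t,0,y)\,dy,\quad
\mathcal D=p^{-1}\iint u^2f(1-f)\,dx\,dy,\quad
\mathcal Q=p^{-1}\iint u(1-u)f^2\,dx\,dy .
$$
We have $a\ge A+\frac12\min\{\langle y\rangle,\lambda^2\}$ and $\int\theta\,dy\le CL^{5d}$, so $\mathcal I\le Ce^{-A/2}$. The bound $u(0,x,y)\le C(1+x)e^{-x}$ for $x\ge0$, together with (a), gives $\eps^2p^{-1}\int u(0,x,y)\Phi_a\,dx\le Ce^{-\gamma a}$. So $F_0\le Ce^{-A/2}$ as well.

{\bf Step 3: the stopping time.} Let $\sigma_1=T\wedge\inf\{t:F_t\ge1\}$ and $\sigma=\sigma_1\wedge\sigma_0$. By \eqref{F}, the drift of $e^{-F}$ is $e^{-F}(\mathcal N+\mathcal D-\mathcal I)$. Hence
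$$
\E\big(1-e^{-F_{\sigma_1}}\big)+e^{-1}\,\E\int_0^{\sigma_1}(\mathcal N+\mathcal D)\,dt\le F_0+CTe^{-A/2}\le Ce^{-A/2}.
$$
With Lemma \ref{lem:noise}, this gives the bound on $\P(\sigma<T)$. Taking expectations in \eqref{F} gives $\E\int_0^{\sigma_1}\mathcal Q\,dt\le Ce^{-A/2}$.

{\bf Step 4: the pointwise bound.} Let $t\le\sigma$, $x\ge L/4$ and $\theta(t,y)\ge1/2$. The last condition implies $|y|\le L^5$, and it holds for all $|y|\le L^4$. Suppose first that $t\ge\eps^2$. Duhamel's formula for $\bar u$ over one unit of the original time gives
$$
u(t,x,y)\le e\,{\bf P}_1u(t-\eps^2)(x,y)+CN^{-2/5}.
$$
The kernel of ${\bf P}_1$ gives mass at most $N^{-1}$ to the points with $x'<0.24L$ or $|y'-y|>1$. At the other points, \eqref{order} and $a\le C\lambda^2$ give $Nf\ge N^{0.23}$. Since $N\sum_{y'}\int uf\,dx'=F\le1$, we obtain $u(t,x,y)\le N^{-1/5}$. For $t<\eps^2$, the same formula started from time $0$ and the decay of $u(0,\cdot)$ give the same bound. This proves (2).

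{\bf Step 5: conclusion.} If $f>1/2$, then $\theta>1/2$ and $x>L/4$, so $u\le1/2$ up to time $\sigma$ by Step 4. Thus at every point either $f\le1/2$ or $u\le1/2$, and so
$$
u^2f^2\le u^2f(1-f)+u(1-u)f^2 .
$$
By Step 3,
\begin{equation}\label{budget}
\E\int_0^\sigma p^{-1}\iint(u^2f+uf^2)\,dx\,dy\,dt\le Ce^{-A/2}.
\end{equation}
We have $\theta\ge\frac12e^{-\langle y\rangle}$ and $a\le e^{(C_1+1)T}(A+\langle y\rangle)$. By \eqref{order}, there is $R$, independent of $A$, such that $f\ge c_A\,\rho^{1/2}\Phi$ for some $c_A>0$. So $F\le1$ and \eqref{budget} give (1). Finally, if $|y|\le r$ and $a'\ge e^{(C_1+1)T}(A+1+r)$, then $\Phi(x-a')\le2f$ for large $N$, and \eqref{budget} gives (3). \done

\end{document}
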